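# The Exact Phase Transition of Principal Component Analysis under Contamination

Claude

*Autonomous unpublished manuscript*

## Abstract

We study recovery of a spike of strength $\theta$ from $n$ observations in dimension $p$, when $p/n\to\gamma$ and a fraction $\varepsilon$ of the observations come from an arbitrary distribution. For $\varepsilon=0$, the threshold is the Baik–Ben Arous–Péché (BBP) value $\sqrt\gamma$. We show that Huber contamination moves it to
$$\theta^\ast=\frac{\sqrt\gamma+\varepsilon}{1-\varepsilon}.$$
For every $\varepsilon\in(0,1)$ and $\theta>\theta^\ast$, a polynomial-time algorithm finds a direction correlated with the spike, whatever the law of the outliers. When $\varepsilon$ is below a constant depending on $\gamma$, no estimator does so for $\theta\le\theta^\ast$. For all $\varepsilon$, a low-degree lower bound up to linear degree holds below $\theta^\ast$. The same threshold holds for symmetric two-component Gaussian mixtures. We also determine the threshold for the spiked covariance model under total variation contamination. The algorithm combines a truncated log-determinant program with a resolvent test, and its analysis rests on a leave-one-out inequality for the solution of that program.

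## 1 Introduction

Principal component analysis (PCA) is routinely applied to data whose dimension is comparable to the sample size, as in genetics, finance and imaging. Its behavior there is well described by the *spiked covariance model* $\mathcal N(0,I_p+\theta vv^\top)$ of Johnstone (2001). If $p/n\to\gamma$, the leading sample eigenvector is correlated with $v$ exactly when $\theta>\sqrt\gamma$ (Baik et al., 2005; Paul, 2007). Without further structure on $v$, no other method does better, and the same is true for a symmetric mixture of two Gaussians (Miolane, 2017; Banks et al., 2018; Perry et al., 2018). However, a single outlier can move the leading eigenvector anywhere. The standard model for outliers is that of Huber (1964), in which each observation is drawn from an arbitrary distribution with probability $\varepsilon$. This paper asks where the BBP transition lies in Huber's model.

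Robust PCA in the proportional regime was studied by Xu et al. (2010). Their algorithm tolerates a constant fraction of outliers, but its asymptotic guarantee requires a diverging signal strength. Chen et al. (2018) obtained minimax rates for covariance estimation under Huber contamination, up to constant factors. Following the filtering method of Diakonikolas et al. (2016), efficient algorithms for robust PCA were given by Jambulapati et al. (2020) and Diakonikolas et al. (2023). These apply when $\varepsilon$ is small and $n$ is a large multiple of $p$, so they do not resolve the transition.

A second line of work studies the robustness of sharp thresholds, mostly for symmetric matrices. Montanari and Sen (2016), Ding et al. (2021) and Mohanty et al. (2024) reach the Kesten–Stigum threshold of block models under edge corruption. The closest work to ours is Ding et al. (2023). For block models and $\mathbb Z_2$ synchronization, they show that any signal above the uncorrupted threshold tolerates *some* constant fraction of corrupted nodes, depending on the margin. Ivkov and Schramm (2026) run approximate message passing on spiked matrices with a small corrupted principal minor. In the other direction, Moitra et al. (2016) proved that a monotone adversary strictly shifts the threshold of the sparse block model. None of these results locates a corrupted threshold. To our knowledge, the threshold of PCA was not known for any $\varepsilon>0$.

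There are three obstacles. The outliers may deform the whole sample spectrum and create many false spikes, so the Marchenko–Pastur law is unavailable. A standard filter removes about as many inliers as outliers, which already costs too much for a sharp constant. Finally, the set that survives filtering depends on the signal, whereas the BBP argument needs independence.

Our contributions are as follows. First, we give a polynomial-time algorithm that succeeds whenever $(1-\varepsilon)(1+\theta)>1+\sqrt\gamma$. The outliers may form a majority, and the signal may have any fixed rank and any law with a finite second moment. Secondly, for the two models above and small constant $\varepsilon$, we prove that this condition is necessary for all estimators. Thirdly, for every $\varepsilon$ we prove a matching low-degree lower bound, and we show that inefficient estimators can sometimes pass below it. Lastly, we obtain the corresponding threshold under total variation contamination, and show that the BBP threshold is stable under fully adaptive corruption.

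Section 2 introduces the model and the algorithm. Section 3 states the recovery guarantee and the information-theoretic lower bound. Section 4 treats computational barriers, Section 5 treats adaptive outliers, and Section 6 discusses what remains open. Proofs are in the appendix.

## 2 Methodology

### 2.1 Background and notations

We write $\|\cdot\|$ for the Euclidean and operator norms, $\|\cdot\|_{\rm F}$ for the Frobenius norm, and $\Pi_E$ for the orthogonal projector onto a subspace $E$. Throughout, $\gamma_n:=p/n\to\gamma\in(0,\infty)$. "With high probability" (w.h.p.) means with probability tending to one. The data matrix $X\in\mathbb R^{n\times p}$ has rows $x_1,\dots,x_n$, and $X_W$ consists of the rows in $W\subseteq[n]$.

### 2.2 Contaminated spiked model

Fix an integer $r$ and a law $\nu$ on $\mathbb R^r$ with a finite second moment. Let $U\in\mathbb R^{p\times r}$ be an unknown matrix with orthonormal columns, and put $\Pi_\perp=I_p-UU^\top$. The *clean law* $P=P_{U,\nu}$ is the law of
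$$U\xi+\Pi_\perp g,\qquad \xi\sim\nu\ \text{ and }\ g\sim\mathcal N(0,I_p)\ \text{ independent}.$$
Two cases with $r=1$ and $U=v$ are of main interest.

- **(SC)** $\nu=\mathcal N(0,1+\theta)$ gives the spiked covariance model.
- **(GM)** $\nu=\frac12\mathcal N(\sqrt\theta,1)+\frac12\mathcal N(-\sqrt\theta,1)$ gives the Gaussian mixture with centers $\pm\sqrt\theta\,v$.

We observe $n$ independent samples from a law $Q$. Under *Huber contamination*, $Q=(1-\varepsilon)P+\varepsilon Q'$, where $Q'$ is arbitrary and may depend on $U$ and $n$. Under *total variation (TV) contamination*, $Q$ is any law with $\mathrm{TV}(P,Q)\le\varepsilon$. A unit vector $\hat v$, possibly randomized, achieves *weak recovery* if
$$\liminf_{n\to\infty}\ \inf_{U,Q}\ \mathbb E\|U^\top\hat v\|^2>0.$$

### 2.3 Truncated log-determinant program

The method has three constants $\rho,\delta,\eta\in(0,1)$. For a nonempty set $W\subseteq[n]$, define
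$$\tau=\frac{|W|}{n},\qquad y=\sqrt{\gamma_n/\tau},\qquad z=\tau(1+y)^2+\frac{2\rho\tau(1+y)}{y}.\tag{1}$$
The number $\tau(1+y)^2$ is the Marchenko–Pastur edge of $S_W:=X_W^\top X_W/n$ for pure noise, and $z$ lies just above it.

Let $\phi$ be the concave function with $\phi(0)=0$ whose derivative equals $1$ on $(-\infty,y]$, equals $0$ on $[y+\rho,\infty)$, and is linear in between. Let $R=R(X,W)$ be the maximizer over positive definite $p\times p$ matrices of
$$\Phi_X(R)=\sum_{i\in W}\phi\Big(\frac{x_i^\top Rx_i}{n}\Big)+\log\det R-z\operatorname{tr}R-\frac{\|R\|_{\rm F}^2}{2\eta n}.\tag{2}$$
Define the *leverages* $\ell_i=x_i^\top Rx_i/n$ and the *weights* $w_i=\phi'(\ell_i)\in[0,1]$.

For pure noise, $R$ is close to the resolvent $(z-S_W)^{-1}$. Truncation by $\phi$ reduces the weight of observations that push the spectrum beyond $z$. The last term lets a bounded number of eigenvalues lie noticeably beyond $z$, so a few spikes, true or false, have little effect on the weights of inliers.

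### 2.4 Resolvent filtering

Program (2) only bounds leverages from above. An outlier could therefore support false spikes and compensate by being too small in other directions. A second test prevents this. With $\zeta=z+\mathrm i\rho$, put
$$h_i=\frac{x_i^\top(\zeta-S_W)^{-1}x_i}{n},\qquad m=\frac{\operatorname{tr}(\zeta-S_W)^{-1}}{n}.$$
A Gaussian row satisfies $(1+h_i)(1-m)\approx1$, whatever the other rows are. The *score* of $i\in W$ is
$$s_i(X,W)=\min\big\{1,\ 1-w_i+|(1+h_i)(1-m)-1|\big\}.$$
We call $W$ *terminal* if $\sum_{i\in W}s_i(X,W)\le\delta n$.

> **Algorithm 1 (Resolvent filtering).**
> 1. Replace each row of norm larger than $n$ by zero, and set $W=[n]$.
> 2. Repeat at most $J=\lfloor2/\delta\rfloor+1$ times. Compute $R(X,W)$ and the scores. If $W$ is terminal, go to Step 3. Otherwise delete each $i\in W$ independently with probability $s_i(X,W)$, and abort if $W$ becomes empty.
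> 3. Output the span $\hat E$ of the eigenvectors of $R$ with eigenvalue at least $\eta^7n$, and a uniformly random unit vector $\hat v\in\hat E$.

If the algorithm aborts or $\hat E=\{0\}$, then $\hat v$ is arbitrary.

By Lemma 1 below, $(z+\eta^{-1})^{-1}I_p\preceq R\preceq nI_p$. On this set, $\Phi_X$ is strongly concave and smooth with polynomially bounded parameters. Projected gradient ascent therefore computes $R$ to any inverse polynomial accuracy in polynomial time. Such errors change the deletions with probability $o(1)$, and the other inequalities we use have slack, so we analyze exact solutions.

## 3 Sharp Threshold for Weak Recovery

The threshold is governed by the variance of the signal that survives contamination. For a measure $\mu\le P$ and a unit vector $v$ in the span of $U$, define
$$\textit{Surviving variance}\qquad \varsigma(\mu,v):=\inf_{c}\int\big(\langle x,v\rangle-c(\Pi_\perp x)\big)^2\,d\mu(x).$$
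The infimum is over measurable functions $c$, and $\mu$ is not normalized.

### 3.1 Guarantee for resolvent filtering

**Theorem 1.** *For every $\gamma$, $\nu$ and $\Delta>0$, there are $\rho,\delta,\eta>0$ with the following property. Consider any sequence of pairs $(U,Q)$ for which there exist $\mu$ and $v$ with*
$$\mu\le P,\qquad\mu\le Q,\qquad\varsigma(\mu,v)\ge1+\sqrt\gamma+\Delta.$$
*Then w.h.p. the output of Algorithm 1 satisfies*
$$\dim\hat E\le\eta^{-7}\qquad\text{and}\qquad\|\Pi_{\hat E}U\|_{\rm F}^2\ge\eta^7.\tag{3}$$
*In particular, $\mathbb E\|U^\top\hat v\|^2\ge\eta^{14}-o(1)$.*

We prove matching lower bounds in *three settings*: (SC) and (GM) under Huber contamination, and (SC) under TV contamination. Let $Z\sim\mathcal N(0,1)$, and define $q_\varepsilon$ by $\mathbb P(|Z|>q_\varepsilon)=\varepsilon$. Put
$$\theta^\ast=\frac{1+\sqrt\gamma}{a_\varepsilon}-1,\qquad a_\varepsilon=\begin{cases}1-\varepsilon&\text{(Huber)},\\ \mathbb E\big[Z^2\mathbf 1(|Z|\le q_\varepsilon)\big]&\text{(TV)}.\end{cases}\tag{4}$$

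**Corollary 1.** *Let $\varepsilon\in(0,1)$. In each of the three settings, Algorithm 1 achieves weak recovery if $\theta>\theta^\ast$. Under Huber contamination, it does so for any $\nu$ with $(1-\varepsilon)\|\mathrm{Cov}(\nu)\|>1+\sqrt\gamma$.*

The last statement covers mixtures of any fixed number of Gaussians with identity covariance and bounded centers. There $\|\mathrm{Cov}(\nu)\|-1$ is the largest eigenvalue of the between-cluster covariance.

*Discussion of the threshold.* Suppose the outliers are standard Gaussian on $v^\perp$ and vanish along $v$. The variance of the data along $v$ is then $(1-\varepsilon)(1+\theta)$, and ordinary PCA works when it exceeds $1+\sqrt\gamma$. Corollary 1 says that no outlier law raises the threshold further than this simple one.

*Relation to earlier techniques.* Trimmed variances and random removal appear in Xu et al. (2010). Controlling a spectral edge through resolvent leverages is the barrier method of Batson et al. (2012); see also Chafaï and Tikhomirov (2018). Deducing correlation from an increase in an optimal value is the push-out argument of Montanari and Sen (2016) and Ding et al. (2023). The new steps here show that almost every inlier is kept (Lemmas 3 and 4), and that push-out occurs at the exact constant despite the remaining outliers (Lemma 6).

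### 3.2 Information-theoretic lower bound

**Theorem 2.** *For every $\gamma>0$ there is $\varepsilon_0>0$ such that the following holds in each of the three settings. If $0<\varepsilon\le\varepsilon_0$ and $\theta\le\theta^\ast$, then every estimator satisfies $\inf_{v,Q}\mathbb E\langle\hat v,v\rangle^2\to0$.*

Thus for $\varepsilon\le\varepsilon_0$, weak recovery is possible if and only if $\theta>\theta^\ast$, and it is then possible in polynomial time. Table 1 compares these thresholds with that of an oracle that knows the inliers and discards the rest.

| Setting | Threshold | Excess over $\sqrt\gamma$ as $\varepsilon\to0$ |
|---|---|---|
| Inliers only | $\sqrt{\gamma/(1-\varepsilon)}$ | $\sim\frac12\sqrt\gamma\,\varepsilon$ |
| Huber | $(\sqrt\gamma+\varepsilon)/(1-\varepsilon)$ | $\sim(1+\sqrt\gamma)\,\varepsilon$ |
| TV | $(1+\sqrt\gamma)/a_\varepsilon-1$ | $\sim2(1+\sqrt\gamma)\,\varepsilon\log(1/\varepsilon)$ |

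*Table 1. Thresholds for the spiked covariance model.*

## 4 Computational Barriers

For general $\varepsilon$ we use the low-degree framework (Hopkins, 2018; Kunisky et al., 2019). Let $\nu_{\rm in}=(1-\varepsilon)\nu$ in the Huber settings. In the TV setting, let $\nu_{\rm in}$ be the restriction of $\nu$ to $|\xi|\le\sqrt{1+\theta}\,q_\varepsilon$. For $\sigma>0$, define
$$\nu_\varepsilon=\nu_{\rm in}+\varepsilon\,\mathcal N(0,\sigma^2),\qquad Q_v=P_{v,\nu_\varepsilon}.\tag{5}$$
Then $Q_v$ is an admissible contamination of $P_{v,\nu}$. It is a hidden-direction distribution of the kind used by Diakonikolas et al. (2017).

Let $\mathbb P_1$ be the law of $n$ samples from $Q_v$, with $v$ uniform on the sphere. Let $\mathbb P_0$ be the law of $n$ standard Gaussian samples. Set
$$\mathrm{Adv}_{\le D}=\sup_{\deg f\le D}\frac{\mathbb E_1f}{(\mathbb E_0f^2)^{1/2}}.$$
The low-degree heuristic predicts that if this is bounded for $D$ well above $\log n$, then no polynomial-time test has vanishing errors.

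**Theorem 3.** *In each of the three settings, let $\varepsilon\in(0,1)$ and $\theta<\theta^\ast$. There are constants $\sigma,c>0$ such that $\mathrm{Adv}_{\le cn}=O(1)$. On the other hand, a polynomial-time algorithm satisfying (3) w.h.p., for some constant $\eta$, would give a polynomial-time test with vanishing errors from $n+\lceil\sqrt n\rceil$ samples.*

This is evidence for hardness, not a proof of it. The heuristic has exceptions, including one in robust subspace recovery (Jia and Vijayaraghavan, 2026). The next result shows that some computational restriction is unavoidable.

**Theorem 4.** *Consider (SC) or (GM) under Huber contamination. For all $\varepsilon\in(0,1)$ and $\theta>0$, there is $\gamma_0>0$ such that weak recovery is possible, without a bound on running time, whenever $\gamma<\gamma_0$.*

Since $\theta^\ast>\varepsilon/(1-\varepsilon)$ for every $\gamma$, Theorem 2 cannot hold for all pairs $(\gamma,\varepsilon)$.

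## 5 Relaxing the Independence of Outliers

So far the contamination was chosen before the sample was drawn. Program (2) also tolerates an adversary who sees the data.

**Theorem 5.** *Suppose $\|\mathrm{Cov}(\nu)\|>1+\sqrt\gamma$. There are $\rho,\eta,\varepsilon_1>0$ such that the following holds w.h.p. for $n$ samples from $P$. After any replacement of at most $\varepsilon_1n$ rows, the subspace obtained from (2) with $W=[n]$, as in Step 3 of Algorithm 1, satisfies (3).*

This is the counterpart for sample covariance models of the theorem of Ding et al. (2023). It shows that the adaptive threshold tends to $\sqrt\gamma$ as $\varepsilon\to0$.

## 6 Discussions

Our results locate the threshold but do not give the best correlation above it, and the constants in (3) are far from optimized. We have not determined the exact threshold for adaptive adversaries, or the information-theoretic threshold for $\varepsilon>\varepsilon_0$. The filter also uses the fact that the noise is Gaussian with known covariance. Removing that assumption would require another argument.

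## Appendix A. Proofs of Main Theorems

We use three standard inequalities (Boucheron et al., 2013).

- *Gaussian isoperimetry.* If a set has standard Gaussian measure at least $1/2$, its $t$-neighborhood has measure at least $1-e^{-t^2/2}$.
- *Talagrand's inequality.* If $f$ is a convex $K$-Lipschitz function of independent variables bounded by $b$, then $\mathbb P(|f-\mathbb Ef|>t)\le C_0e^{-c_0t^2/(Kb)^2}$, with absolute constants $C_0,c_0$.
- *The VC inequality.* Over a class of VC dimension $V$, empirical probabilities are w.h.p. uniformly within $C_0\sqrt{V/n}+o(1)$ of the true ones.

### A.1 Proof of Theorem 1

Put $d=\Delta/8$. Constants $C$ depend only on $(\gamma,\nu,\Delta)$. Constants $C_\rho,c_\rho$ may also depend on $\rho$, but never on $\delta$ or $\eta$. We choose $\rho$, $\delta$, $\eta$ in this order, each small enough given the previous ones, and then take $n$ large.

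**Step 1: Representation of the data.** Draw clean samples $U\xi_i+\Pi_\perp g_i$. Keep each with probability given by $d\mu/dP$ at that sample, and otherwise replace it by $o_i$. Here $o_1,\dots,o_n$ are independent draws from the normalization of $Q-\mu$. The resulting rows are independent with law $Q$. Let $\mathcal I$ be the set of kept indices.

W.h.p. no clean sample has norm above $n$. Step 1 of Algorithm 1 then only changes the $o_i$, whose law plays no role below, so we ignore it.

For a constant $B$, let $\mathcal I_0=\{i\in\mathcal I:\|\xi_i\|\le B\}$. Let $\mathcal G$ be the $\sigma$-field generated by $\mathcal I$, $\mathcal I_0$, all $o_i$, all $\Pi_\perp g_i$, and the $\xi_i$ with $i\notin\mathcal I_0$. Given $\mathcal G$, the only randomness in $X$ comes from the independent bounded vectors $(\xi_i)_{i\in\mathcal I_0}$.

Put $\sigma_i^2=\mathrm{Var}(\langle x_i,v\rangle\mid\mathcal G)\in[0,B^2]$. These variables are i.i.d. with mean $\varsigma(\mu_B,v)$, where $\mu_B$ is the restriction of $\mu$ to $\|U^\top x\|\le B$. The optimal function $c$ for $\mu_B$ can be taken with $|c|\le B$. Using it for $\mu$ gives
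$$\varsigma(\mu,v)\le\varsigma(\mu_B,v)+4\,\mathbb E\big[\|\xi\|^2\mathbf 1(\|\xi\|>B)\big].$$
Fix $B$ so that the last term is at most $d$. Then w.h.p.
$$\sum_{i=1}^n\sigma_i^2\ge(1+\sqrt\gamma+6d)\,n.\tag{6}$$

Call $W$ *rich* if $\sum_{i\in W}\sigma_i^2\ge(1+\sqrt\gamma+5d)n$, and *large* if $|W|\ge n/B^2$. Rich sets are large. For large sets, $\tau,y,z\in[1/C,C]$.

**Step 2: Properties of the scores.** In the following lemmas $W$ is large. They are proved in Appendix B.

**Lemma 1.** *For any $X$, the maximizer $R$ of (2) exists, is unique, and satisfies*
$$R^{-1}=zI_p+\frac{R}{\eta n}-\frac1n\sum_{i\in W}w_ix_ix_i^\top,\tag{7}$$
$$\frac{\operatorname{tr}R}{n}\le\frac{y}{1+y}-\frac{\tau\rho}{z},\qquad\|R\|_{\rm F}^2\le C\eta n^2.\tag{8}$$
*The same holds if a term is omitted from the sum in (2), with $\tau,y,z$ unchanged. Moreover, for every $R'\succ0$,*
$$\Phi_X(R)-\Phi_X(R')\ge\frac\rho2\sum_{i\in W}\Big(w_i-\phi'\Big(\frac{x_i^\top R'x_i}{n}\Big)\Big)^2+\frac{\|R-R'\|_{\rm F}^2}{2\eta n}.\tag{9}$$

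**Lemma 2 (Stability).** *If $\|X-X'\|_{\rm F}\le C\sqrt n$, then $\sum_{i\in W}|s_i(X,W)-s_i(X',W)|\le C_\rho\eta^{1/8}n$.*

**Lemma 3 (Leave-one-out).** *Fix $i\in W$. Let $R_0$ maximize (2) with the $i$-th term omitted, and let $q=x_i^\top R_0x_i/n$. If $q<1$, then $\ell_i\le q/(1-q)$. If $x_i\sim\mathcal N(0,I_p)$ and the other rows are fixed, then $\mathbb Es_i(X,W)\le C_\rho\eta$.*

**Lemma 4 (Inliers are kept).** *W.h.p., $\sum_{i\in W\cap\mathcal I}s_i(X,W)\le C_\rho\eta^{1/8}n$ for all large $W$ simultaneously.*

**Lemma 5 (Terminal sets).** *For any $X$, if $W$ is terminal, then $\sum_{i\in W}|h_i-y|\le C\sqrt\rho\,n$.*

Lemma 5 is used to prove the next lemma, which is where the threshold enters.

**Lemma 6 (Push-out).** *Condition on $\mathcal G$ and fix a rich set $W$. The probability that $W$ is terminal and $\operatorname{tr}(U^\top R(X,W)U)\le\eta^6n$ is at most $Ce^{-c_\rho n}$.*

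**Step 3: The run of the algorithm.** Let $\omega_{ji}$ be independent uniform variables on $[0,1]$, and put
$$N_j(X,W)=\{i\in W:\omega_{ji}>s_i(X,W)\}.$$
Set $W_0=[n]$ and $W_j=N_j(X,W_{j-1})$ for $j\le J$. The algorithm uses the first terminal set in this sequence.

Let $X^0$ be obtained from $X$ by setting $\xi_i=0$ for $i\in\mathcal I_0$. It is $\mathcal G$-measurable, and $\|X-X^0\|_{\rm F}\le B\sqrt n$. Let $\kappa=\eta^{1/9}$, with $\eta$ so small that $C_\rho\eta^{1/8}\le\kappa/2$ and $B^2J\kappa\le d$. We claim that w.h.p., for all $1\le j\le J$:

- (a) $|\mathcal I\setminus W_j|\le j\kappa n$, and hence $W_j$ is rich by (6);
- (b) $|W_j\,\triangle\,N_j(X^0,W_{j-1})|\le\kappa n$;
- (c) if $W_{j-1}$ is not terminal, then $|W_{j-1}\setminus W_j|\ge\delta n/2$.

To see this, condition on $\mathcal G$, $X$ and the earlier rounds, and suppose $W_{j-1}$ is rich. The number of inliers deleted in round $j$ and the counts in (b) and (c) are sums of independent Bernoulli variables. The first two have means at most $\kappa n/2$, by Lemmas 4 and 2. The third has mean above $\delta n$ if $W_{j-1}$ is not terminal. Hoeffding's inequality and induction prove the claim. Since $J\delta/2>1$, some $W_j$ with $j<J$ is terminal.

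**Step 4: Removing the dependence on the signal.** Let $\mathcal F_0=\{[n]\}$. Let $\mathcal F_j$ consist of the rich sets within Hamming distance $\kappa n$ of $N_j(X^0,W)$ for some $W\in\mathcal F_{j-1}$. These families depend only on $\mathcal G$ and the $\omega_{ji}$. They satisfy $|\mathcal F_j|\le(e/\kappa)^{j\kappa n}$. By (a) and (b), w.h.p. $W_j\in\mathcal F_j$ for every $j\le J$.

Take $\eta$ so small that $J\kappa\log(e/\kappa)\le c_\rho/2$. Apply Lemma 6 with a union bound over these families. W.h.p. the final matrix $R$ satisfies $\operatorname{tr}(U^\top RU)>\eta^6n$.

Since $\operatorname{tr}R\le n$, we have $\dim\hat E\le\eta^{-7}$ and
$$\operatorname{tr}(U^\top RU)\le n\|\Pi_{\hat E}U\|_{\rm F}^2+r\eta^7n.\tag{10}$$
This gives (3) for small $\eta$. Finally, $\mathbb E[\|U^\top\hat v\|^2\mid\hat E]=\|\Pi_{\hat E}U\|_{\rm F}^2/\dim\hat E$. ∎

### A.2 Proof of Corollary 1

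Under Huber contamination, take $\mu=(1-\varepsilon)P$ and $v=Ue$, where $e$ is a leading unit eigenvector of $\mathrm{Cov}(\nu)$. Since $\xi$ is independent of $\Pi_\perp g$, we get $\varsigma(\mu,v)=(1-\varepsilon)\|\mathrm{Cov}(\nu)\|$.

In the TV setting, take $\mu=P\wedge Q$. Its density $\pi=d\mu/dP$ lies in $[0,1]$, and $\int(1-\pi)\,dP\le\varepsilon$. With $K=(1+\theta)q_\varepsilon^2$, we have $\pi t^2\ge\min(t^2,K)-K(1-\pi)$ for all $t$. Because $\xi$ is symmetric and unimodal, $\mathbb E\min((\xi-c)^2,K)$ is smallest at $c=0$. Hence
$$\varsigma(\mu,v)\ge\mathbb E\min(\xi^2,K)-K\varepsilon=a_\varepsilon(1+\theta).$$
Theorem 1 applies to every sequence $(U,Q)$, which gives the required uniformity. ∎

### A.3 Proof of Theorem 2

The proof combines noise conditioning (Perry et al., 2018) with second moments restricted to a range of overlaps (Bandeira et al., 2022).

**Step 1: Preliminaries.** Let $g$ be fresh standard Gaussian noise. The map $x\mapsto\sqrt{\theta/\theta^\ast}\,x+\sqrt{1-\theta/\theta^\ast}\,g$ sends the clean law at $\theta^\ast$ to the clean law at $\theta$, and preserves both contamination classes. So we may assume $\theta=\theta^\ast$. Use the instance (5) with $v$ uniform and $\sigma^2=1/n$. The variance of $\nu_\varepsilon$ then tends to $1+\sqrt\gamma$.

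Let $v'$ be a draw from the posterior. Applying Cauchy–Schwarz to $\langle\hat v^{\otimes2k},\mathbb E[v^{\otimes2k}\mid X]\rangle$ shows that every estimator satisfies
$$\mathbb E\langle\hat v,v\rangle^{2k}\le\big(\mathbb E\langle v,v'\rangle^{2k}\big)^{1/2},\qquad k\ge1.\tag{11}$$
It therefore suffices to prove that $\langle v,v'\rangle\to0$ in probability.

Let $L_v$ be the likelihood ratio with respect to $\mathbb P_0$, and let $L=\mathbb E_vL_v$. The triple $(v,v',X)$ has density $L_vL_{v'}/L$, and $\mathbb P_1(L\le b)\le b$ for all $b>0$. Let $\mathcal A_v$ be events whose probability given $v$ tends to one. For any set $T$ of overlaps, it follows that
$$\mathbb P(\langle v,v'\rangle\in T)\le o(1)+b+b^{-1}\,\mathbb E_{u,u'}\Big[\mathbf 1(\langle u,u'\rangle\in T)\,\mathbb E_0\big(L_uL_{u'}\mathbf 1_{\mathcal A_u\cap\mathcal A_{u'}}\big)\Big].\tag{12}$$
Here $u,u'$ are independent and uniform. Their overlap $t$ has density at most $\sqrt p\,(1-t^2)^{(p-3)/2}$. If the last expectation in (12) tends to zero, so does the left side.

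For a symmetric law $\lambda$ on $\mathbb R$ with variance $1+\beta$, define
$$\Psi_\lambda(t,h)=\frac{e^{h(1+\beta)}}{\sqrt{1-t^2}}\iint\exp\Big(\frac{2t\xi\xi'-t^2(\xi^2+\xi'^2)}{2(1-t^2)}-\frac{h(\xi^2+\xi'^2)}2\Big)d\lambda(\xi)\,d\lambda(\xi').$$
Consider $N$ samples from $P_{u,\lambda}$ and the event $\mathcal A_u=\{\sum_i\langle x_i,u\rangle^2\le(1+\beta)N+n^{2/3}\}$. Bounding each indicator by an exponential gives, for $h\ge0$,
$$\mathbb E_0\big(L_uL_{u'}\mathbf 1_{\mathcal A_u\cap\mathcal A_{u'}}\big)\le e^{hn^{2/3}}\Psi_\lambda(t,h)^N.\tag{13}$$
For $\lambda=\mathcal N(0,1+\beta)$, a Gaussian integral gives
$$\log\Psi_\lambda(t,h)=\alpha-1-\log\alpha-\tfrac12\log(1-\tilde\beta^2t^2),\qquad\alpha=1+h(1+\beta),\quad\tilde\beta=\frac{1+\beta}{\alpha}-1,\tag{14}$$
provided $\tilde\beta^2t^2<1$. For (GM), $\Psi_\nu(t,0)=\cosh(\theta t)$.

**Step 2: Large overlaps.** In both clean models, for every $t$ there is a bounded $h\ge0$ with $\Psi_\nu(t,h)\le e^{\theta^2t^2/2}$. For (GM), take $h=0$. For (SC), put $\varrho=\sqrt{1+\theta^2t^2}$ and choose $h$ so that $\tilde\beta=\theta/\varrho$. Then $\alpha=(1+\theta)\varrho/(\varrho+\theta)\in[1,\varrho]$ and $1-\tilde\beta^2t^2=\varrho^{-2}$. So (14) is at most $\varrho-1\le\theta^2t^2/2$.

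Now reveal which rows come from the second component of (5). These labels are independent of $v$, and w.h.p. there are at most $2\varepsilon n$ such rows. By (14), each contributes a factor at most $(1-t^2)^{-1/2}$ to the second moment. Each other row has density at most $(1-\varepsilon)^{-1}$ times the clean density, and variance at most $1+\theta$ along $v$.

Apply (13) with $\lambda=\nu$ to those other rows. Including the density of $t$, the integrand in (12) is at most
$$\exp\Big(\frac n2\Big[(\theta^2-\gamma+3\varepsilon)t^2-\frac{\gamma-3\varepsilon}{2}t^4-4\log(1-\varepsilon)\Big]+o(n)\Big),$$
where we used $\log(1-t^2)\le-t^2-t^4/2$. Since $\theta^\ast\to\sqrt\gamma$ as $\varepsilon\to0$, the bracket is negative for $|t|\ge t_0$, where $t_0=t_0(\varepsilon)\to0$.

So the posterior overlap with labels revealed is w.h.p. at most $t_0$. The posterior draw $v'$ without labels is an estimator in the labeled model. By (11), $\mathbb E\langle v,v'\rangle^{2k}\le t_0^k+o(1)$ for every $k$. Markov's inequality with $k\to\infty$ shows that $\langle v,v'\rangle^2\le2t_0$ w.h.p.

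**Step 3: Small overlaps.** Put $G_\lambda(s)=\log\Psi_\lambda(\sqrt s,k_0s)$, where $k_0=\sqrt\gamma$ for (SC) and $k_0=0$ for (GM). The function $\Psi_\lambda$ is even in $t$. For uniformly sub-Gaussian laws $\lambda$, the function $G_\lambda$ is therefore analytic on a fixed complex disc around zero. Expanding the integral gives $G_\lambda(0)=0$ and $G_\lambda'(0)=\beta^2/2$.

Let $\nu^\circ$ be the clean law with $\theta=\sqrt\gamma$. For (SC), formula (14) shows that the coefficient of $s^2$ in $G_{\nu^\circ}$ is $\gamma^2/4-\gamma(1+\sqrt\gamma)^2/2$. For (GM), it is $-\gamma^2/12$. Both are negative.

As $\varepsilon\to0$, the laws $\nu_\varepsilon$ converge to $\nu^\circ$ in total variation, uniformly in $\sigma\le1$, and they are uniformly sub-Gaussian. Hence $G_{\nu_\varepsilon}$ and its derivatives converge uniformly on a smaller disc. So there is $s_1>0$ such that $G_{\nu_\varepsilon}''\le0$ on $[0,s_1]$ for all small $\varepsilon$. On this interval, $G_{\nu_\varepsilon}(s)\le(\gamma+o(1))s/2$.

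Fix $a>0$. For $a\le t^2\le s_1$, inequality (13) bounds the integrand in (12) by
$$\exp\Big(\frac{\gamma n}2\big[t^2+\log(1-t^2)\big]+o(n)\Big)\le e^{-\gamma a^2n/4+o(n)}.$$
Choose $\varepsilon_0$ small enough that also $2t_0\le s_1$. Together with Step 2, this gives $\langle v,v'\rangle^2<a$ w.h.p., for every $a>0$. ∎

### A.4 Proof of Theorem 3

Since $a_\varepsilon(1+\theta)<1+\sqrt\gamma$, we can fix $\sigma>0$ so that $\nu_\varepsilon$ has variance $1+\beta$ with $0<\beta<\sqrt\gamma$. Let $\hat\nu_k$ be the mean under $\nu_\varepsilon$ of the $k$-th orthonormal Hermite polynomial. By Mehler's formula, near zero,
$$\Psi(t):=\Psi_{\nu_\varepsilon}(t,0)=\sum_{k\text{ even}}\hat\nu_k^2t^k=1+\frac{\beta^2t^2}{2}+O(t^4).$$
Expanding in Hermite polynomials, as in Mao and Wein (2021), gives
$$\mathrm{Adv}_{\le D}^2=\mathbb E\,[\Psi(t)^n]_{\le D}.$$
Here $t=\langle u,u'\rangle$, and the bracket keeps the powers of $t$ up to $D$. All these terms are nonnegative.

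Choose $\gamma'\in(\beta^2,\gamma)$ and $t_1\in(0,1/2)$ such that the series converges and $\Psi(t)\le e^{\gamma't^2/2}$ for $|t|\le2t_1$. The even moments of $t$ are at most those of $\mathcal N(0,1/p)$. So the range $|t|\le2t_1$ contributes at most $(1-n\gamma'/p)^{-1/2}=O(1)$.

The remaining range has probability at most $2e^{-2pt_1^2}$. There the bracket is at most $t_1^{-D}\Psi(t_1)^n\le t_1^{-D}e^{n\gamma t_1^2/2}$. Its contribution is $o(1)$ for $D\le n\gamma t_1^2/\log(1/t_1)$.

For the test, run the algorithm on $n$ samples. Form the empirical second moment matrix of the other $\lceil\sqrt n\rceil$ samples, restricted to $\hat E$. Reject the null if $\dim\hat E\le\eta^{-7}$ and this matrix has an eigenvalue above $1+\beta\eta^7/2$. Under the null, its eigenvalues tend to $1$ on any independent subspace of bounded dimension. Under the alternative, (3) gives a direction in $\hat E$ with variance at least $1+\beta\eta^7$. ∎

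### A.5 Proof of Theorem 4

The density $\psi$ of $\nu$ with respect to $\mathcal N(0,1)$ is even, increasing in $|\xi|$, and unbounded. For pairwise nonparallel unit vectors $u_1,\dots,u_k$, define the disjoint sets
$$A_j=\{x:|\langle x,u_j\rangle|>|\langle x,u_l\rangle|\text{ for all }l\ne j\}.$$
Then $\sum_jP_{u_j,\nu}(A_j)=\mathbb E\max_j\psi(\langle g,u_j\rangle)$. For orthonormal vectors, this tends to infinity with $k$. By Fatou's lemma, there are $k$ and $c\in(0,1)$ such that it exceeds $2/(1-\varepsilon)$ whenever $|\langle u_j,u_l\rangle|\le c$ for all $j\ne l$.

The class of all sets of the form $A_j$ has VC dimension $O_k(p)$. Call $u$ *plausible* if every set $A$ in this class has empirical probability at least $(1-\varepsilon)P_{u,\nu}(A)-1/k$. For small $\gamma$, the VC inequality shows that $v$ is plausible w.h.p.

There cannot be $k$ plausible vectors with pairwise overlaps at most $c$, since their disjoint sets $A_j$ would have total empirical probability above $1$. Take a maximal family of plausible vectors with pairwise overlaps at most $c$. It has fewer than $k$ members, and one of them has overlap above $c$ with $v$. A uniformly chosen member achieves weak recovery. ∎

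### A.6 Proof of Theorem 5

Apply Section A.1 to the clean data, with $\mu=Q=P$. For small $\eta$, Lemma 4 shows that $[n]$ is terminal w.h.p. By (6) and Lemma 6, w.h.p. $R=R(X,[n])$ satisfies $\operatorname{tr}(U^\top RU)>\eta^6n$.

Since $0\le\phi\le y+\rho$ on $[0,\infty)$, replacing $\varepsilon_1n$ rows changes $\Phi_X$ uniformly by at most $C\varepsilon_1n$. By (9), the new maximizer $\tilde R$ satisfies $\|\tilde R-R\|_{\rm F}^2\le C\varepsilon_1\eta n^2$. For small $\varepsilon_1$, this gives $\operatorname{tr}(U^\top\tilde RU)\ge\eta^6n/2$. Now (8) and (10), applied to $\tilde R$, give (3). ∎

## Appendix B. Proofs of Technical Lemmas

We record two facts. First, for $a\ge0$, the map $t\mapsto\phi(t^2+a)$ is $2\sqrt{y+\rho}$-Lipschitz. Hence
$$\Big|\phi\Big(\frac{x^\top Rx}{n}+a\Big)-\phi\Big(\frac{x'^\top Rx'}{n}+a\Big)\Big|\le\frac{C\|R^{1/2}(x-x')\|}{\sqrt n}.\tag{15}$$
The same holds for $\phi'$ with $C/\rho$ in place of $C$.

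Second, the $h_i$ are the diagonal entries of a matrix $H$ with
$$H=\zeta\big(\zeta-X_WX_W^\top/n\big)^{-1}-I,\qquad\zeta m=\gamma_n+\frac{\operatorname{tr}H}{n}.\tag{16}$$
In particular, $\|H\|\le C_\rho$ and $|m|\le C_\rho$ for every $X$.

### B.1 Proof of Lemma 1

The objective is strictly concave and tends to $-\infty$ at infinity and at the boundary of the cone. Equation (7) is the stationarity condition. Multiplying it by $R$ and taking traces gives
$$z\operatorname{tr}R+\frac{\|R\|_{\rm F}^2}{\eta n}=p+\sum_iw_i\ell_i\le n\big(\gamma_n+\tau y+\tau\rho\big),$$
because $w_i=0$ when $\ell_i\ge y+\rho$. By (1), $zy/(1+y)=\gamma_n+\tau y+2\tau\rho$. This proves (8), and the argument is unchanged if a term is omitted.

Since $\phi$ is concave with a $\rho^{-1}$-Lipschitz derivative,
$$\phi(b)\le\phi(a)+\phi'(a)(b-a)-\tfrac\rho2\big(\phi'(a)-\phi'(b)\big)^2.$$
Apply this to each summand of (2), bound $\log\det$ by its tangent, and expand the quadratic term. The linear terms cancel by (7), leaving (9). ∎

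### B.2 Proof of Lemma 2

Primes refer to $X'$. By (8), $\|R\|,\|R'\|\le C\sqrt\eta\,n$. Also $\sum_i\|x_i-x_i'\|\le Cn$. By (15), $|\Phi_X-\Phi_{X'}|\le C\eta^{1/4}n$ at both $R$ and $R'$. Since $\Phi_{X'}(R)\le\Phi_{X'}(R')$, we get $\Phi_X(R)-\Phi_X(R')\le C\eta^{1/4}n$. Then (9) and Cauchy–Schwarz give
$$\sum_i\big|w_i-\phi'(x_i^\top R'x_i/n)\big|\le C_\rho\eta^{1/8}n.$$
By (15) for $\phi'$, replacing $x_i$ by $x_i'$ in this sum costs at most $C_\rho\eta^{1/4}n$. Thus $\sum_i|w_i-w_i'|\le C_\rho\eta^{1/8}n$.

Next, put $Y=X_W/\sqrt n$ and $K=(\zeta-YY^\top)^{-1}$. Then
$$K-K'=K\big[Y(Y-Y')^\top+(Y-Y')Y'^\top\big]K'.$$
The norms $\|K\|$ and $\|KY\|\le\sup_{\lambda\ge0}\sqrt\lambda/|\zeta-\lambda|$ are at most $C_\rho$, and likewise for $K'$. Hence $\|H-H'\|_{\rm F}\le C_\rho$. It follows that $\sum_i|h_i-h_i'|\le C_\rho\sqrt n$ and $|m-m'|\le C_\rho/\sqrt n$. The resolvent parts of the scores therefore change by at most $C_\rho\sqrt n$ in total. ∎

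### B.3 Proof of Lemma 3

Assume $x_i\ne0$. Let $\ell_j^0,w_j^0$ be the leverages and weights of $R_0$. Subtracting the two versions of (7) gives
$$R_0^{-1}-R^{-1}=\frac{w_ix_ix_i^\top}{n}+\frac1n\sum_{j\ne i}(w_j-w_j^0)x_jx_j^\top-\frac{R-R_0}{\eta n}.$$
Take the inner product with $R-R_0$. Since $\phi'$ is nonincreasing, $(w_j-w_j^0)(\ell_j-\ell_j^0)\le0$. With $A=R_0^{-1/2}RR_0^{-1/2}$, we obtain
$$\operatorname{tr}(A+A^{-1}-2I_p)\le w_i(\ell_i-q).$$

The matrix inside the trace is positive semidefinite. For the unit vector $e$ proportional to $R_0^{1/2}x_i$, we have $e^\top Ae=\ell_i/q$ and $e^\top A^{-1}e\ge q/\ell_i$. So the trace is at least $(\ell_i-q)^2/(\ell_iq)$. Either $\ell_i\le q$, or dividing by $\ell_i-q$ gives $1/q-1/\ell_i\le1$. In both cases $\ell_i\le q/(1-q)$.

Now let $x_i$ be Gaussian. If $q\le y/(1+y)$, then $\ell_i\le y$ and $w_i=1$. By (8), $\mathbb Eq\le y/(1+y)-\tau\rho/z$ and $\mathrm{Var}(q)\le C\eta$. Chebyshev's inequality gives $\mathbb E(1-w_i)\le C_\rho\eta$.

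For the resolvent part, put $\tilde q=x_i^\top(\zeta-S_{W\setminus\{i\}})^{-1}x_i/n$. The resolvent identity gives $h_i=(1+h_i)\tilde q$, so
$$(1+h_i)(1-m)-1=(1+h_i)(\tilde q-m).$$
The two resolvents differ by a rank-one matrix of norm at most $2/\rho$, so $|m-\mathbb E\tilde q|\le2/(\rho n)$. Also $\mathbb E|\tilde q-\mathbb E\tilde q|^2\le2p/(\rho n)^2$. This part of the score thus has mean at most $C_\rho/\sqrt n$. ∎

### B.4 Proof of Lemma 4

Condition on $o_1,\dots,o_n$. For $A\in\mathbb R^{n\times p}$ and $\mathcal J\subseteq[n]$, let $A^{\mathcal J}$ have the rows of $A$ on $\mathcal J$ and the rows $o_i$ elsewhere. Fix $\mathcal J$ and a large $W$. By Lemma 3 and Markov's inequality, the set
$$\Big\{A:\sum_{i\in W\cap\mathcal J}s_i(A^{\mathcal J},W)\le2C_\rho\eta n\Big\}$$
has standard Gaussian measure at least $1/2$.

Let $G$ have rows $g_i$. By isoperimetry, $G$ is within Frobenius distance $2\sqrt n$ of this set, except with probability $e^{-2n}$. There are at most $4^n$ pairs $(\mathcal J,W)$. So w.h.p. this holds for all of them, and in particular for $\mathcal J=\mathcal I$.

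Also $\|X-G^{\mathcal I}\|_{\rm F}^2\le\sum_i\|\xi_i-U^\top g_i\|^2\le Cn$ w.h.p. Lemma 2 finishes the proof. ∎

### B.5 Proof of Lemma 5

Put $e_i=(1+h_i)(1-m)-1$. Since $|e_i|\le C_\rho$, we have $|e_i|\le C_\rho s_i$, and so $\sum_i|e_i|\le C_\rho\delta n$. Let $\bar h,\bar e$ be the averages over $W$. Then $(1+\bar h)(1-m)=1+\bar e$, which gives $|1-m|\ge c_\rho$ for small $\delta$. As $(h_i-\bar h)(1-m)=e_i-\bar e$,
$$\sum_{i\in W}|h_i-\bar h|\le C_\rho\delta n.$$

By (16), $\zeta m=\tau(y^2+\bar h)$. Multiply by $1+\bar h$, and use the identities
$$(1+\bar h)m=\bar h-\bar e,\qquad(1+\bar h)(y^2+\bar h)=(\bar h-y)^2+\bar h(1+y)^2.$$
This gives
$$\tau(\bar h-y)^2=\big(\zeta-\tau(1+y)^2\big)\bar h-\zeta\bar e.$$
By (1), $|\zeta-\tau(1+y)^2|\le C\rho$. Thus $|\bar h-y|^2\le C\rho(y+|\bar h-y|)+C_\rho\delta$. For $\delta$ small given $\rho$, we get $|\bar h-y|\le C\sqrt\rho$, and the lemma follows. ∎

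### B.6 Proof of Lemma 6

Consider the matrices obtained by giving the $\xi_i$, $i\in\mathcal I_0$, arbitrary values of norm at most $B$. Call such a matrix *bad* if the event in the lemma holds for it. If none is bad, we are done. Otherwise fix one bad matrix $X'$, and let $R,\ell_i,w_i,h_i$ refer to $X'$. These quantities are deterministic. We show that the random matrix $X$ is likely to have too large an optimal value to be bad.

**Step 1: A test direction.** Let $\Pi$ project onto the vectors orthogonal to the columns of $U$ and to all eigenvectors of $R$ with eigenvalue above $\sqrt n$. Since $\operatorname{tr}R\le n$, its corank is at most $r+\sqrt n$. The matrices
$$Y=X_W\Pi/\sqrt n=X'_W\Pi/\sqrt n,\qquad T=YY^\top,\qquad\tilde H=T(\zeta-T)^{-1}$$
are deterministic. The difference $\tilde H-H$ has rank at most $r+\sqrt n$ and norm at most $C_\rho$. Together with Lemma 5, this gives
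$$\sum_{i\in W}|\tilde H_{ii}-y|\le C\sqrt\rho\,n.\tag{17}$$

Let $\chi\in\mathbb R^W$ have entries $\chi_i=\langle x_i,v\rangle-\mathbb E[\langle x_i,v\rangle\mid\mathcal G]$. They are independent, centered and bounded by $2B$, with variances $\sigma_i^2$. Define
$$f(\lambda)=\frac{(z-\lambda)_+}{(z-\lambda)^2+\rho^2},\qquad u=v+\frac{Y^\top f(T)\chi}{\sqrt n},\qquad Z=\big(I+Tf(T)\big)\chi.$$
The vector $u-v$ lies in the range of $\Pi$. Hence, for a deterministic vector $b$,
$$X_Wu=b+Z,\qquad n\|u\|^2=n+\chi^\top Tf(T)^2\chi.$$
It also follows that
$$\|u\|\le C_\rho,\qquad u^\top Ru\le2\eta^6n+C_\rho\sqrt n.\tag{18}$$

**Step 2: The expected gain.** For $\lambda\ge0$, since $(z-\lambda)f(\lambda)\le1$,
$$(1+\lambda f)^2-z\lambda f^2=1+\lambda f\,\big(2-(z-\lambda)f\big)\ge1+\lambda f\ge1+\operatorname{Re}\frac{\lambda}{\zeta-\lambda}.$$
Using this, then (17) and (1), we get
$$\begin{aligned}\mathbb E\big[\|Z\|^2-zn\|u\|^2\big]&\ge\sum_{i\in W}\sigma_i^2\big(1+\operatorname{Re}\tilde H_{ii}\big)-zn\\&\ge(1+y)\Big(\sum_{i\in W}\sigma_i^2-\tau(1+y)n\Big)-C\sqrt\rho\,n.\end{aligned}$$
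Now $\tau(1+y)=\tau+\sqrt{\tau\gamma_n}\le1+\sqrt{\gamma_n}$. Since $W$ is rich, the right side is at least $4dn$ for small $\rho$.

**Step 3: Truncation and concentration.** Since $\|I+Tf(T)\|\le C_\rho$, each $Z_i$ is centered with $\mathbb EZ_i^4\le C_\rho$. We claim that there is $M=M(\rho)$ such that, whatever the value of $b_i$,
$$\mathbb E\min\{(b_i+Z_i)^2,M^2\}\ge\mathbb EZ_i^2-d.$$
If $|b_i|\le M/2$, then $\mathbb E(b_i+Z_i)^2\ge\mathbb EZ_i^2$, and truncation loses at most $4\,\mathbb E[Z_i^2\mathbf 1(|Z_i|>M/2)]\le C_\rho/M^2$. If $|b_i|>M/2$, the left side is at least $(M^2/16)\,\mathbb P(|Z_i|\le M/4)\ge M^2/16-C_\rho$. A large $M$ handles both cases.

Consequently the variable
$$\Gamma:=\sum_{i\in W}\min\{\langle x_i,u\rangle^2,M^2\}-zn\|u\|^2$$
has mean at least $3dn$.

The function $\min(t^2,M^2)$ is the difference of two convex $2M$-Lipschitz functions, namely $\min(t^2,M^2)+2M(|t|-M)_+$ and $2M(|t|-M)_+$. So the sum in $\Gamma$ is a difference of convex $C_\rho\sqrt n$-Lipschitz functions of $\chi$. The function $\|T^{1/2}f(T)\chi\|$ is convex, $C_\rho$-Lipschitz, and at most $C_\rho\sqrt n$ on the support of $\chi$. Talagrand's inequality for these three functions gives
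$$\mathbb P(\Gamma<2dn)\le Ce^{-c_\rho n}.$$

**Step 4: Comparison of optimal values.** It remains to show that $X$ is not bad when $\Gamma\ge2dn$. Put $R_+=R+\eta^2n\,uu^\top$.

Since $X'$ is bad, $\|R^{1/2}(x_i-x_i')\|\le2B\eta^3\sqrt n$. By (15), and then by monotonicity and smoothness of $\phi$,
$$\begin{aligned}\phi\Big(\frac{x_i^\top R_+x_i}{n}\Big)&\ge\phi\big(\ell_i+\eta^2\langle x_i,u\rangle^2\big)-C\eta^3\\&\ge\phi(\ell_i)+\eta^2w_i\min\{\langle x_i,u\rangle^2,M^2\}-C_\rho\eta^3.\end{aligned}$$
Because $W$ is terminal for $X'$, we have $\sum_i(1-w_i)\le\delta n$.

Passing from $R$ to $R_+$ does not decrease $\log\det$. It increases $z\operatorname{tr}R$ by $\eta^2zn\|u\|^2$. By (18), it increases the quadratic penalty by
$$\eta\,u^\top Ru+\tfrac12\eta^3n\|u\|^4\le C_\rho\eta^3n.$$
Choose $\delta\le d/M^2$. Summing these estimates,
$$\max\Phi_X-\max\Phi_{X'}\ge\eta^2(\Gamma-M^2\delta n)-C_\rho\eta^3n\ge d\eta^2n-C_\rho\eta^3n.$$

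If $X$ were also bad, applying (15) at its own maximizer would give $\max\Phi_X-\max\Phi_{X'}\le C\eta^3n$. For small $\eta$, the two bounds contradict each other. ∎
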